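\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\BMM}{\textup{\textsc{bmm}}}
\newcommand{\PMM}{\textup{\textsc{pmm}}}

\begin{document}

\title{The Distance-$k$ Conjecture and\\ Optimal Constant-Depth Tradeoffs for Iterated Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\normalsize
We settle three questions about the power of bounded depth.
\begin{itemize}
\item We prove the Distance-$k$ Conjecture of Karde\c{s} and Rossman. Two players who hold $n$-bit strings at Hamming distance $k$, and who must find a differing coordinate in $d$ rounds, need a message of $\Omega(\frac{k}{d^6\log k})\cdot\log n$ bits. For fixed $d$ this is optimal up to the factor $\log k$.
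\item For every constant $D\ge2$ and all $2\le k\le n^{1/140}$, the minimum size of a depth-$D$ circuit for the product of $k$ Boolean $n\times n$ matrices is $n^{\Theta(k^{1/\lfloor D/2\rfloor})}$. This closes the gap between the exponents $k^{1/D}$ and $k^{2/D}$ left by Chen, Oliveira, Servedio and Tan for small-distance connectivity.
\item In the same range, the minimum size for permutation matrices is $n^{\Theta(k^{1/(D-1)})}$. The previous lower bound, due to Rossman, had exponent about $k^{1/2D}$ and required $k\le\log^*n$.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

Multiplying permutation matrices is complete for $L$, and multiplying Boolean matrices is complete for $NL$. A long line of work, aimed ultimately at separating these classes from $NC^1$, asks whether divide-and-conquer is the best that a shallow circuit can do. For products of $k$ matrices, Rossman \cite{Ros24} showed that it is, provided the formula is monotone and $k\le\log\log n$. With negations, his bounds are weaker and hold for a smaller range of $k$. We give matching lower bounds at every constant depth, with negations, for $k$ up to a power of $n$.

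The lower bounds of \cite{Ros18,Ros24} compare inputs that differ only along one planted path. Karde\c{s} and Rossman \cite{KR26} recently asked for a theory of such \emph{local} lower bounds. They posed a test problem to which the classical methods do not appear to apply, and conjectured that it is hard. We prove their conjecture with a nearly optimal exponent.

\S\ref{sec:problems} and \S\ref{sec:games} describe the two settings, \S\ref{sec:results} states our results, and \S\ref{sec:related} compares them with earlier work.

\subsection{Iterated matrix multiplication problems}\label{sec:problems}

Given Boolean $n\times n$ matrices $M^{(1)},\dots,M^{(k)}$, the problem $\BMM_{n,k}$ asks for the $(1,1)$-entry of their product over $(\vee,\wedge)$. Equivalently, it asks whether a layered graph of width $n$ and length $k$ has a path from its source to its sink. It is therefore a special case of distance-$k$ connectivity on $(k+1)n$ vertices. The problem $\PMM_{n,k}$ adds the promise that every $M^{(i)}$ is a permutation matrix.

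Divide-and-conquer multiplies $k^{1/d}$ matrices at a time, in $d$ stages. In general a stage uses two levels of gates. For permutations a stage can be written either as a DNF or as a CNF, so adjacent levels merge.

\begin{prop}[see {\cite[\S1.3]{Ros24}}]\label{prop:upper}
When $k^{1/d}$ is an integer, there are monotone formulas with at most $kn^{dk^{1/d}}$ leaves
\begin{enumerate}[\quad\normalfont(I)]
\item of depth $2d$ for $\BMM_{n,k}$, and
\item of depth $d+1$ for $\PMM_{n,k}$.
\end{enumerate}
\end{prop}

\subsection{Local Karchmer--Wigderson games}\label{sec:games}

In the \emph{Distance-$k$ KW Game} of \cite{KR26}, Alice and Bob receive $x,y\in\{0,1\}^n$ at Hamming distance exactly $k$. They exchange $d$ alternating deterministic messages, each taking at most $m$ values. Then both must name a coordinate on which $x$ and $y$ differ. For odd $k$ and odd-weight $x$, this is the Karchmer--Wigderson game \cite{KW90} of parity restricted to nearby inputs. The promise is not a rectangle, so a protocol does not yield a circuit.

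The following facts are noted in \cite{KR26}. Two rounds and $(k+1)\lceil\log n\rceil$ bits always suffice. For even $k$, every protocol uses $\frac k2\log n-O_k(1)$ bits. For odd $k$, $2\lceil\log n\rceil$ bits suffice when the number of rounds is unrestricted. The \emph{Distance-$k$ Conjecture} says that for all $d$ and $C$, once $k$ and then $n$ are large enough, no $d$-round protocol has $m\le n^C$.

The same paper conjectures this for a game in which lower bounds are harder to prove.

\begin{df}[Distance-$k$ Chopping Game \cite{KR26}]
Let $k$ be odd. A position is an ordered pair $(A,B)$ of subsets of $\{0,1\}^n$, initially the two parity classes. In each round Spoiler chooses $A'\subseteq A$ with $|A'|\ge|A|/m$, Duplicator chooses any $B'\subseteq B$, and play continues from $(B',A')$. Spoiler wins on reaching a position in which every point, on either side, has a coordinate where it differs from all points of the other side at distance exactly $k$ from it.
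\end{df}

A $d$-round protocol gives Spoiler a win in $d$ rounds. He keeps the inputs that send the most common message, and at the end each player's answer is the required coordinate.

\subsection{Our results}\label{sec:results}

\begin{thm}[The Distance-$k$ Conjecture]\label{thm:local}
There is an absolute constant $\gamma$ with the following property. Let $C,d\ge1$ be integers, and let $k\ge\gamma Cd^6\log(2Cd)$ be odd. For all sufficiently large $n$, Duplicator survives $d$ rounds of the Distance-$k$ Chopping Game with $m=n^C$. In particular, the Distance-$k$ KW Game has no $d$-round protocol with $m\le n^C$.
\end{thm}

Together with the even case from \cite{KR26}, this gives $m\ge n^{\Omega(k/(d^6\log k))}$ for all $k$ that are large in terms of $d$. So a constant number of rounds saves at most a factor $O(\log k)$ in communication over two rounds. The matrix problems behave very differently.

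\begin{thm}[Size-depth tradeoffs]\label{thm:matrix}
For all $d\ge1$ and $2\le k\le n^{1/140}$, size $n^{\Omega(k^{1/d}/d)}$ is required by both
\begin{enumerate}[\quad\normalfont(I)]
\item circuits of depth $2d+1$ computing $\BMM_{n,k}$, and
\item circuits of depth $d+1$ solving $\PMM_{n,k}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:tight}
For every constant $D\ge2$ and all $2\le k\le n^{1/140}$, the minimum size of a depth-$D$ circuit or formula is $n^{\Theta(k^{1/\lfloor D/2\rfloor})}$ for $\BMM_{n,k}$ and $n^{\Theta(k^{1/(D-1)})}$ for $\PMM_{n,k}$.
\end{cor}

The upper bounds in the corollary are Proposition~\ref{prop:upper}, after padding with identity matrices. Thus the $NL$-complete problem needs two levels of gates for each stage that the $L$-complete problem performs in one.

\paragraph{What is not proved.}
For growing $d$, Theorem~\ref{thm:matrix} loses a factor $d$ in the exponent. It also does not capture the additional factor $d$ that separates formulas from circuits in \cite{Ros24}. It therefore does not subsume that paper's bounds when $d$ is near $\log k$, and it does not separate $NC^1$ from $L$. In Theorem~\ref{thm:local} we do not know whether the factor $\log k$ is necessary.

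\subsection{Related work}\label{sec:related}

\subsubsection{Previous lower bounds}

Ajtai \cite{Ajt89} showed that distance-$k$ connectivity is not in $AC^0$ for any unbounded $k$. For $\PMM_{n,k}$ with $k\le\log n$, Beame, Impagliazzo and Pitassi \cite{BIP98} obtained size $n^{k^{\exp(-O(d))}}$. Rossman proved an $n^{\Omega(\log k)}$ bound for shallow formulas when $k\le\log\log n$ \cite{Ros18}. He later proved $n^{\Omega(dk^{1/(2d+O(1))})}$ for formulas of depth $d+1$ solving $\PMM_{n,k}$ when $k\le\log^*n$ \cite{Ros24}.

For general graphs and $k\le n^{1/5}$, Chen, Oliveira, Servedio and Tan \cite{COST16} proved $n^{\Omega(k^{1/D}/D)}$ at depth $D$, against an upper bound of $n^{O(k^{2/D})}$. Theorem~\ref{thm:matrix}(I) gives their bound at twice the depth, and (II) gives it for permutations.

For the local games, Karde\c{s} and Rossman \cite{KR26} settled two rounds. They also proved $m\ge n^{\Omega(k^{1/d}/d)}$ for the restricted class of affine strategies, and raised the possibility of an exponent linear in $k$. Top-down lower bounds for the ordinary parity game are known at depth three \cite{HJP95}, at depth four \cite{GRSS23}, and now at all constant depths \cite{Kor26}.

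\subsubsection{Techniques}

The proof of Theorem~\ref{thm:local} uses neither a switching lemma nor polynomials. Its notion of a point close to a set descends from the limits of \cite{HJP95} and the mirror sets of \cite{GRSS23}. Spread random sets come from \cite{Tal10,ALWZ21}, and partitioning a distribution into spread parts is a familiar step in lifting theorems \cite{GPW17}. The new ingredients are the Flipping Lemma and a strategy that tracks midpoints between the two sides. A round then adds to the distance between the sides instead of multiplying it.

Theorem~\ref{thm:matrix} uses random projections, following \cite{RST15,COST16}. For (I) we design a projection that removes \emph{two} levels of a circuit at once. Its analysis uses the principle from \cite{Ros08,Ros18} that a shallow circuit rarely notices a planted subgraph that has many copies in the background. For (II) we adapt Razborov's encoding proof of the switching lemma \cite{Raz95} by erasing part of the input.

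\subsection{Outline of the paper}

\S\ref{sec:prelim} collects definitions and two quoted results. \S\ref{sec:flip} proves two lemmas on dense subsets of the cube, and \S\ref{sec:game} derives Theorem~\ref{thm:local} from them. Parts (I) and (II) of Theorem~\ref{thm:matrix} are proved in \S\ref{sec:bmm} and \S\ref{sec:pmm}. These last two sections are independent of \S\ref{sec:flip}--\ref{sec:game} and of each other.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$.

\subsection{Circuits}

Circuits have AND and OR gates of unbounded fan-in, and their inputs are literals or constants. \emph{Size} is the number of wires. The \emph{height} of a gate is the largest number of gates on a path from an input to it, the gate included. \emph{Depth} is the height of the output. A \emph{projection} replaces each variable by a constant or a variable, and it increases neither decision-tree depth nor the width of a CNF or DNF.

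For $k\ge2$, a circuit for either matrix problem has size at least $n-1$. Otherwise it reads no entry in some two rows of $M^{(k)}$, and on a suitable input, swapping these rows changes the answer. Theorem~\ref{thm:matrix} is therefore immediate when $k^{1/d}=O(d)$.

\begin{la}[Switching lemma \cite{Has86}]\label{la:hastad}
Let $f$ be a CNF or DNF of width $s$. Independently leave each variable free with probability $p$, and otherwise give it a uniform value. The restricted function has decision-tree depth at least $D$ with probability at most $(5ps)^D$.
\end{la}

\subsection{Sets and spread distributions}

We identify subsets of $[n]$ with points of $\{0,1\}^n$ and write $+$ for symmetric difference. The \emph{density} of $V\subseteq\{0,1\}^n$ is $|V|/2^n$.

\begin{la}[Frankl and F\"uredi \cite{FF85}]\label{la:ff}
Fix $0\le t<r$. A family of $r$-subsets of $[n]$ in which no two members share exactly $t$ elements has size $O(n^{\max\{t,\,r-t-1\}})$.
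\end{la}

\begin{df}
A random set $z\subseteq[n]$ is \emph{$p$-spread} if $\Pr[J\subseteq z]\le p^{|J|}$ for every nonempty $J\subseteq[n]$.
\end{df}

\begin{la}\label{la:spread}
\begin{enumerate}[\quad\normalfont(a)]
\item A random set contained in a $p$-spread set is $p$-spread.
\item A $p$-spread set, conditioned on an event of probability $\beta$, is $(p/\beta)$-spread.
\item If $z_1$ is $p_1$-spread and $z_2$ is $p_2$-spread given $z_1$, then $z_1\cup z_2$ is $(p_1+p_2)$-spread.
\item Let $z$ be any random set, let $r>0$, and let $K$ be inclusion-maximal with $\Pr[K\subseteq z]\ge r^{|K|}$. Conditioned on $K\subseteq z$, the set $z\setminus K$ is $r$-spread.
\end{enumerate}
\end{la}

\begin{proof}
Parts (a) and (b) are immediate. For (c), sum the bound $p_1^{|I|}p_2^{|J\setminus I|}$ over $I\subseteq J$. For (d), maximality gives $\Pr[K\cup J\subseteq z]<r^{|K|+|J|}$ for every nonempty $J$ disjoint from $K$.
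\end{proof}

\section{Dense subsets of the cube}\label{sec:flip}

In this section and the next, $n$ is sufficiently large. \emph{Constants} may depend on the fixed parameters, but not on $n$, on $p$, or on any subset of the cube. The exception is bounds on path lengths, whose $O(\cdot)$ hides only absolute constants.

\begin{df}[Spread neighborhood]
For $A\subseteq\{0,1\}^n$, let $N^\ell_p(A)$ be the set of points $u$ for which there is a $p$-spread random set $z$ such that always $|z|\le\ell$ and $u+z\in A$. We call $z$ a \emph{path} from $u$ to $A$.
\end{df}

If $p<1$, a path can avoid any prescribed coordinate. Paths also compose. Suppose $z$ is $p$-spread, $|z|\le\ell$, and $u+z\in N^{\ell'}_q(A)$ with probability at least $\beta$. Then Lemma~\ref{la:spread}(a)--(c) gives
\begin{equation}\label{eq:compose}
 u\in N^{\ell+\ell'}_{p/\beta+q}(A).
\end{equation}

\subsection{The Flipping Lemma}

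Start at a typical point of a dense set and flip a spread set of coordinates. The next lemma says that one can return to the dense set by a short path that is again spread. In particular, the return does not have to undo the flips.

\begin{la}[Flipping Lemma]\label{la:flip}
Fix $0<\eps<1$ and integers $c,s\ge1$. There is an integer
\[ L=L(\eps,c,s)=O\big(c\,\eps^{-2}\log(2s)+s/\eps\big) \]
with the following property. Let $V$ have density at least $n^{-c}$, and let $0<p\le n^{-2\eps}$. Then for at least half of the points $a\in V$, every $p$-spread random set $S$ with $|S|\le s$ satisfies $a+S\in N^L_{pn^{2\eps}}(V)$ with positive probability.
\end{la}

\begin{proof}
Put $r=pn^\eps$. Let $s_0=s$ and $s_{h+1}=\lfloor(1-\eps/2)s_h\rfloor$, and let $H$ be the first index with $s_H=0$. Define
\[ T_h=\lceil2(c+1)/\eps\rceil+s_h,\qquad L_h=2\sum_{i=h}^{H-1}T_i,\qquad q_h=(H-h)\,r\log n. \]
Since $H\le1+(2/\eps)\ln s$ and $\sum_hs_h\le2s/\eps$, the number $L=L_0$ has the stated order. Also $q_0\le pn^{2\eps}$.

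Call $a\in V$ \emph{$h$-obstructed} if some $O(p)$-spread set $S$ with $|S|\le s_h$ always has $a+S\notin N^{L_h}_{q_h}(V)$. The implied constant is the same for all points, but may depend on $h$. If the lemma fails, then half of $V$ is $0$-obstructed. No point is $H$-obstructed, because $a+\emptyset\in V$. It therefore suffices to assume that a constant fraction of $V$ is $h$-obstructed, where $h<H$, and to show that a constant fraction is $(h+1)$-obstructed.

\paragraph{Taking copies.}
An obstructing set is never empty. At the cost of constant factors, we may assume that all points of a set $V_0\subseteq V$ with $|V_0|=\Omega(|V|)$ have obstructing sets of one exact size $\sigma$, where $1\le\sigma\le s_h$. Let $t=\lceil2(c+1)/(\eps\sigma)\rceil$ and $T=t\sigma$, so that $2(c+1)/\eps\le T\le T_h$.

Choose $v\in V_0$ uniformly. Given $v$, let $S_1,\dots,S_t$ be independent copies of its obstructing set, and put $\xi=S_1\cup\dots\cup S_t$ and $u=v+\xi$. Given $v$, the set $\xi$ is $O(p)$-spread. With probability $1-o(1)$ the copies are disjoint, that is, $|\xi|=T$.

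\paragraph{Partitioning into cells.}
For each possible value of $u$, give each $T$-set $Z$ the weight $\Pr[v=u+Z,\ \xi=Z]$. This is at most $O(p^Tn^c2^{-n})$. As long as the remaining $T$-sets have total weight at least $2^{-n-2}$, apply Lemma~\ref{la:spread}(d) to their normalized weights to obtain a set $K$. Remove the remaining sets that contain $K$, and call them a \emph{cell} with \emph{kernel} $K$. The weight left over, summed over all $u$, is at most $1/4$. So with probability at least $1/2$, the pair $(u,\xi)$ lies in a cell.

A cell has weight at least $r^{|K|}2^{-n-2}\ge r^T2^{-n-2}$, and it has at most $n^{T-|K|}$ members. Hence $n^{\eps T}\le O(n^{T-|K|+c})$, and
\[ T-|K|\ \ge\ \eps T-c-1\ \ge\ \eps T/2. \]
So whenever $(u,\xi)$ lies in a cell, some copy has at most $(1-\eps/2)\sigma$ elements in the kernel. By renumbering, we may assume that the following event $E$ has probability at least $1/(2t)$: the pair $(u,\xi)$ lies in a cell, and $S'=S_1\cap K$ has size at most $s_{h+1}$.

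\paragraph{Resampling.}
When $(u,\xi)$ lies in a cell, draw $\xi'$ afresh from that cell according to weight, and put $v'=u+\xi'\in V$. Define
\[ w=\big(\xi\setminus(S_1\cup K)\big)+(\xi'\setminus K), \]
and let $w=\emptyset$ outside the cells. Since $K\subseteq\xi\cap\xi'$, on the event $E$ we have
\[ (v+S_1)+w=v'+S'. \]
The first part of $w$ lies in $S_2\cup\dots\cup S_t$, which is $O(p)$-spread given $(v,S_1)$. The second part is $r$-spread given all earlier choices. Thus $w$ is $O(r)$-spread given $(v,S_1)$, and $|w|\le2T_h$.

We always have $v+S_1\notin N^{L_h}_{q_h}(V)$, and $q_h-q_{h+1}=r\log n$. By \eqref{eq:compose}, the probability that $(v+S_1)+w\in N^{L_{h+1}}_{q_{h+1}}(V)$ is therefore $O(1/\log n)$. Consequently the event
\[ E':\qquad E\text{ holds and }v'+S'\notin N^{L_{h+1}}_{q_{h+1}}(V) \]
has probability at least a constant $\beta>0$.

Within each cell, $(v',\xi')$ has the same distribution as $(v,\xi)$. Since $S'\subseteq\xi'$, for all $a$ and $J$ we get
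\[ \Pr[E',\ v'=a,\ J\subseteq S']\ \le\ O(p)^{|J|}/|V_0|. \]
The case $J=\emptyset$ shows that at least $\beta|V_0|/2$ points $a$ satisfy $\Pr[E',\ v'=a]\ge\beta/(2|V|)$. For each such point, $S'$ conditioned on $E'$ and $v'=a$ is $O(p)$-spread. All these points are $(h+1)$-obstructed.
\end{proof}

\subsection{Padding}

The next lemma will let us lengthen a path to an exact distance.

\begin{la}\label{la:pad}
Fix $j,h\ge1$, and let $V\subseteq\{0,1\}^n$. Let $Q$ be the set of $a\in V$ for which some set $F(a)$ of at most $h$ coordinates meets every $2j$-set $w$ with $a+w\in V$. Then $Q$ has density $O(n^{-j})$.
\end{la}

\begin{proof}
Choose $u\in\{0,1\}^n$ and $R\subseteq[n]$ uniformly and independently. Let $\mathcal F$ be the family of $2j$-sets $Z\subseteq R$ such that $u+Z\in Q$ and $F(u+Z)\cap R=\emptyset$. If $Q$ has density $\delta$, then
$\Ex|\mathcal F|\ge\delta\binom{n-h}{2j}2^{-2j-h}$.

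Suppose $Z,Z'\in\mathcal F$ share exactly $j$ elements. Then $Z+Z'$ is a $2j$-set that leads from $u+Z$ to a point of $V$ and avoids $F(u+Z)$, which is impossible. By Lemma~\ref{la:ff}, $|\mathcal F|=O(n^j)$.
\end{proof}

\section{Lower bound for the Distance-$k$ games}\label{sec:game}

In this section we prove Theorem~\ref{thm:local}. Let $m=n^C$, and put
\begin{gather*}
 \eps=\frac1{3d+6},\qquad s=\frac{C+3}\eps,\qquad p_j=n^{-1+3\eps j},\qquad c_j=1+j(C+s+4),\\
 c=c_{d+1},\qquad L=L(\eps,c,s),\qquad \ell_j=1+jL.
\end{gather*}

\subsection{Duplicator's strategy}

\begin{df}
A \emph{$j$-certificate} for a position $(A,B)$ consists of a set $V$ of density at least $n^{-c_j}$ and a random pair $(v,z)$, with $v\in V$ and $|z|\le\ell_j$, such that
\begin{enumerate}[\quad(a)]
\item always $v+z\in A$, and $\Pr[v+z=x]\ge1/(2|A|)$ for every $x\in A$;
\item $\Pr[v=a,\ J\subseteq z]\le n^2p_j^{|J|}/|V|$ for all $a\in V$ and $J\subseteq[n]$;
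\item always $v+S\in N^{\ell_{j+1}}_{p_{j+1}}(B)$ for every $S\subseteq z$ with $|S|\le s$.
\end{enumerate}
\end{df}

The initial position has a $0$-certificate: take $V=B$, a uniform $v\in B$, and an independent uniform singleton $z$. The next two lemmas show that Duplicator can maintain a certificate. The first finds many midpoints after Spoiler's move.

\begin{la}\label{la:chop}
Suppose that $(A,B)$ has a $j$-certificate, where $j\le d$, and that $A'\subseteq A$ has size at least $|A|/m$. Then there is a set $V'$ of density at least $n^{-c_{j+1}}$ with
\[ V'\subseteq N^{\ell_j}_{p_{j+1}}(A')\cap N^{\ell_{j+1}}_{p_{j+1}}(B). \]
\end{la}

\begin{proof}
By (a), $\Pr[v+z\in A']\ge1/(2m)$. By (b) with $J=\emptyset$, at least $|V|/(4mn^2)$ points $a$ satisfy $\Pr[v=a,\ v+z\in A']\ge1/(4m|V|)$. Fix such a point, and condition on $v=a$ and $v+z\in A'$. Now (b) gives $\Pr[J\subseteq z]\le n^{C+3}p_j^{|J|}$ for all $J$.

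Apply Lemma~\ref{la:spread}(d) with $r=p_jn^\eps\le p_{j+1}$. The resulting set $K$ satisfies $n^{\eps|K|}\le n^{C+3}$, so $|K|\le s$. Conditioned on $K\subseteq z$, the set $z\setminus K$ is an $r$-spread path from $a+K$ to $A'$. By (c), we also have $a+K\in N^{\ell_{j+1}}_{p_{j+1}}(B)$.

Let $V'$ consist of the points $a+K$. Each arises from at most $n^{s+1}$ points $a$, so $|V'|\ge|V|\,n^{-C-s-4}$.
\end{proof}

\begin{la}\label{la:prune}
In the setting of Lemma~\ref{la:chop} with $j<d$, there is $B'\subseteq B$ such that $(B',A')$ has a $(j+1)$-certificate.
\end{la}

\begin{proof}
Write $p=p_{j+1}$. Apply the Flipping Lemma to $V'$ with parameter $2p$, and let $V^*\subseteq V'$ be the half that it provides. Each $a\in V^*$ has a $p$-spread path $z$ to $B$ with $|z|\le\ell_{j+1}$. Call $z$ \emph{safe} if $a+S\in N^L_{2pn^{2\eps}}(V')$ for every $S\subseteq z$ with $|S|\le s$.

The path is safe with probability at least $1/2$. Otherwise we could condition on its being unsafe and choose an offending subset $S$. This set would be $2p$-spread, contrary to $a\in V^*$. Moreover, \eqref{eq:compose} gives
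\[ N^L_{2pn^{2\eps}}(V')\subseteq N^{L+\ell_j}_{2pn^{2\eps}+p}(A')\subseteq N^{\ell_{j+2}}_{p_{j+2}}(A'). \]
Choose $v\in V^*$ uniformly, and let $z$ be its path conditioned on being safe. Then (c) holds, and $\Pr[v=a,\ J\subseteq z]\le4p^{|J|}/|V'|$.

For $0\le i\le n$, let $B_i$ be the set of $y\in B$ with $2^{-i-1}<\Pr[v+z=y]\le2^{-i}$. The points outside these sets have total probability at most $1/2$, so some $B_i$ has probability at least $1/(2n+2)$. Let $B'$ be this set, and condition on $v+z\in B'$. This gives (a) and preserves (c). It also gives (b) with the set $V'$, since $8(n+1)\le n^2$.
\end{proof}

\subsection{A certified position is not a win for Spoiler}

Put $\ell=\ell_{d+1}$ and $L'=L(\eps,c+1,\ell)$.

\begin{la}\label{la:alive}
Let $k\ge L'+\ell+2c+2$ be odd. Suppose that $A$ and $B$ lie in opposite parity classes and that $(A,B)$ has a $j$-certificate for some $j\le d$. Then there is $x\in A$ such that, for every $i\in[n]$, some $y\in B$ at distance exactly $k$ from $x$ has $y_i=x_i$.
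\end{la}

\begin{proof}
Let $p=p_{d+1}$, so that $pn^{2\eps}=n^{-\eps}$. Lemma~\ref{la:chop} with $A'=A$ gives a set $V'\subseteq N^\ell_p(A)\cap N^\ell_p(B)$ of density at least $n^{-c}$. Condition each path to $B$ on its most likely size. We obtain an integer $b\le\ell$ and a set $V_1\subseteq V'$ with $|V_1|\ge|V'|/(\ell+1)$, all of whose points have an $(\ell+1)p$-spread path to $B$ of size exactly $b$. In particular, all points of $V_1$ have the same parity.

Let $V_2$ consist of the points $a\in V_1$ with the following property: for every $e$ with $c+1\le e\le k$ and every set $F$ of at most $k$ coordinates, there is a $2e$-set $w$ disjoint from $F$ with $a+w\in V_1$. By Lemma~\ref{la:pad}, $V_2$ has density at least $n^{-c-1}$. Apply the Flipping Lemma to $V_2$, with the paths to $A$ in the role of $S$. It yields a point $x\in A\cap N^{L'}_{n^{-\eps}}(V_2)$.

Given $i$, choose $z_1\not\ni i$ with $|z_1|\le L'$ and $x+z_1\in V_2$. Since $A$ and $B$ have opposite parities, $|z_1|+b$ is odd. Hence $k-|z_1|-b=2e$ with $c+1\le e\le k$. Choose a $2e$-set $w$ disjoint from $z_1\cup\{i\}$ with $x+z_1+w\in V_1$. Finally, choose a value $z_2$ of that point's path to $B$ which is disjoint from $z_1\cup w\cup\{i\}$. This is possible because $(k+1)(\ell+1)p<1$. The point $y=x+z_1+w+z_2$ is as required.
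\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{la:prune}, Duplicator can ensure that the position after $j\le d$ rounds has a $j$-certificate. By Lemma~\ref{la:alive}, none of these positions is a win for Spoiler, provided $k\ge L'+\ell+2c+2$. It remains to bound this quantity. We have $s=O(Cd)$ and $c=O(Cd^2)$, so $L=O(Cd^4\log(2Cd))$. Hence $\ell=O(Cd^5\log(2Cd))$ and $L'=O(Cd^6\log(2Cd))$.
\end{proof}

\section{Tradeoff (I) for Boolean matrices}\label{sec:bmm}

In this section we prove Theorem~\ref{thm:matrix}(I). We hide a path of length $u$ among many incomplete paths. An OR of narrow CNFs can notice the hidden path only by noticing a proper part of it, and such parts are indistinguishable from the incomplete paths.

Throughout, $u$ exceeds a sufficiently large absolute constant, $r\ge u^{20}$ is an integer, and
\[ w=2ru^2,\qquad D=\lceil10u^2\log r\rceil,\qquad p=(10D)^{-2}. \]

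\subsection{The projection}

Let $\ell\in\{2,u\}$. A \emph{gadget of length $\ell$} is a directed graph with layers $0,\dots,\ell$. Layers $0$ and $\ell$ each contain one \emph{terminal}, and every other layer contains $w$ vertices. All edges from one layer to the next are possible, and each is a Boolean variable. Edges entering layer $i$ have \emph{position} $i$. The gadget's \emph{value} is $1$ if the edges set to $1$ contain a path from the first terminal to the second. We identify an assignment with its set of edges of value $1$.

For a nonempty interval $I\subseteq[\ell]$, a path of \emph{type} $I$ has one edge at each position in $I$. We consider $N\le r^{u/10}$ gadgets of the same length, on disjoint sets of variables.

\begin{df}[The random projection]
Independently in each gadget $G$, choose one \emph{main path} $\alpha_G$ of type $[\ell]$, and $r$ labeled \emph{decoys} of each type $I\ne[\ell]$. These paths are chosen uniformly at random, subject to sharing no vertices other than terminals. Independently of this, each decoy is \emph{present} with probability $(1-p)/2$, \emph{starred} with probability $p$, and \emph{absent} otherwise.

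Let $X$ be the union of the present decoys. The projection has one new variable $z_G$ for each gadget, and it maps $z$ to
\[ x_z=X\cup\bigcup_{G\,:\,z_G=1}\alpha_G. \]
\end{df}

There are at most $ru^2=w/2$ paths in a gadget, so the choice is possible. No decoy joins the two terminals, so the value of $G$ on $x_z$ is $z_G$. Starred decoys are used only in the analysis.

\begin{la}[Two-level switching lemma]\label{la:two}
Let $f=\Phi_1\vee\dots\vee\Phi_\Sigma$, where $\Sigma\le r^{u/4}$. Assume that either
\begin{enumerate}[\quad\normalfont(i)]
\item $\ell=u$ and each $\Phi_i$ is a CNF of width less than $u$, or
\item $\ell=2$ and each $\Phi_i$ is a literal or a constant.
\end{enumerate}
Then, except with probability $5r^{-u/2}$, the function $z\mapsto f(x_z)$ has a decision tree of depth less than $u$.
\end{la}

\subsection{Critical patterns}

A \emph{context} $\sigma$ assigns values to the variables $z_G$ for $G$ in some set $B$ of gadgets. Let $x_\sigma$ be the input $x_z$ in which all other variables are $0$. Let $\mathcal F_B$ denote the following information: which decoys are present, their vertices, and the paths $\alpha_G$ for $G\in B$. It determines $x_\sigma$. Given $\mathcal F_B$, the main paths outside $B$ are independent, and each is uniform on the vertices not used by present decoys.

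A \emph{pattern} $P$ is a nonempty set of pairs (gadget, position) that omits at least one position of every gadget. Its \emph{pieces} are its maximal intervals of positions within a gadget. Write $\alpha(P)$ for the corresponding edges of the main paths. A pattern on gadgets outside $B$ is \emph{critical} for a function $g$ at $\sigma$ if
\[ g(x_\sigma\cup\alpha(P))\ne g(x_\sigma) \]
and no proper subcollection of the pieces of $P$ has this property. Let $\mu_j(g,\sigma)$ be the expected number, given $\mathcal F_B$, of critical patterns with $j$ pieces.

Call $\sigma$ \emph{good} if $\mu_j(g,\sigma)\le(6\sqrt r)^{-j}$ for all $1\le j<u$ and all $g\in\{f,\Phi_1,\dots,\Phi_\Sigma\}$. This event is determined by $\mathcal F_B$.

\begin{la}\label{la:good}
Except with probability $2r^{-u}$, every context with $|B|<u$ is good.
\end{la}

\begin{proof}
By Hoeffding's inequality, except with probability $Nu^2e^{-r/8}\le r^{-u}$, every gadget has at least $r/4$ non-present decoys of each type. Call this event $\mathcal E$. It is determined by $\mathcal F_\emptyset$.

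Fix $g$ and $\sigma$. Once we fix all the paths, and the statuses of the decoys inside $B$, the value $g(x_\sigma)$ is a function of one presence bit for each decoy outside $B$. This function is a projection of $g$, and the statuses apply to it a random restriction with parameter $p$. Split this restriction into two, each with parameter $1/(10D)$. Apply Lemma~\ref{la:hastad} first to the CNFs and then to their OR. The resulting function $g^*$ of the starred decoys has decision-tree depth at least $D$ with probability at most $(\Sigma+1)2^{-D}$.

Let $\pi$ be this probability conditioned on $\mathcal F_B$. By Markov's inequality, $\pi\le2^{-D/2}$ except with probability $r^u2^{-D/2}$. There are at most $r^{u^2}$ contexts and $r^u$ functions $g$, and $2^{D/2}\ge r^{5u^2}$. So, except with probability $r^{-u}$, the bound on $\pi$ holds for all $g$ and $\sigma$. Assume from now on that it does and that $\mathcal E$ holds.

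Let $Y_j$ count the inclusion-minimal sets $Q$ of starred decoys with $g^*(Q)\ne g^*(\emptyset)$ that have size $j$. If $g^*$ has a decision tree of depth less than $D$, then $Y_j\le D^j$. Indeed, on any proper subset $Q'$ of such a set $Q$, the tree must query an element of $Q\setminus Q'$. So $Q$ can be built one element at a time with at most $D$ choices per step. In every case $Y_j\le(Nu^2r)^j\le2^{D/2}$. Hence
\[ \Ex[Y_j\mid\mathcal F_B]\le2D^j. \]

For a lower bound, take a pattern $P$ with $j$ pieces. For each piece, choose a non-present decoy of the same type in the same gadget. There are at least $(r/4)^j$ ways to do so. Different pieces in one gadget occupy disjoint sets of inner layers. Given $\mathcal F_B$, the chosen decoys therefore have the same joint distribution as the pieces of $\alpha(P)$. Independently of their vertices, they are all starred with probability at least $p^j$. It follows that
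\[ \Ex[Y_j\mid\mathcal F_B]\ge(pr/4)^j\mu_j(g,\sigma). \]
Thus $\mu_j(g,\sigma)\le(800D^3/r)^j$. This is at most $(6\sqrt r)^{-j}$, because $u\le r^{1/20}$ and $r$ is large.
\end{proof}

\subsection{Proof of Lemma~\ref{la:two}}

\paragraph{The decision tree.}
The nodes are contexts, and the root is the empty context. At a node $\sigma$, let $g_\sigma=f$ if $f(x_\sigma)=0$. Otherwise let $g_\sigma$ be the first $\Phi_i$ that is true at $x_\sigma$. If $g_\sigma$ has a critical pattern at $\sigma$ with fewer than $u$ pieces, choose one and query all the gadgets that it touches. If it has none, output $f(x_\sigma)$. The construction fails if it reaches a context with $|B|\ge u$.

\paragraph{Correctness at a leaf.}
Suppose that $z$ extends a leaf $\sigma$ and that $f(x_z)\ne f(x_\sigma)$. Note that $x_z\supseteq x_\sigma$. We look for a pattern with fewer than $u$ edges that changes the value of $g_\sigma$. A minimal subcollection of its pieces with this property would be critical, a contradiction. In case (ii), a single edge changes the relevant literal, and a single edge is a pattern. So consider case (i).

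If $f(x_\sigma)=1$, then some clause of $g_\sigma$ is false at $x_z$. Fewer than $u$ edges of $x_z\setminus x_\sigma$ occur in this clause. They form a pattern, and adding them to $x_\sigma$ falsifies $g_\sigma$.

If $f(x_\sigma)=0$, then some $\Phi_i$ is true at $x_z$. Start from $x_\sigma$, and repeat the following step as long as $\Phi_i$ is false. The first false clause is true at $x_z$, so it contains a positive literal on an edge of $x_z$ that has not yet been added. Add that edge. If the process stops within $u-1$ steps, the added edges form the required pattern.

The leaf can therefore be wrong only if the following event $\mathcal R_\sigma$ occurs: for some $i$, such a process can add $u$ edges, all on main paths outside $B$. Given $\mathcal F_B$, there are at most $\Sigma u^u$ candidate sequences of edges. Any $u$ edges on main paths touch at least $u-1$ inner vertices, and each of those vertices is uniform among at least $w/2$ possibilities. Hence
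\begin{equation}\label{eq:repair}
 \Pr[\mathcal R_\sigma\mid\mathcal F_B]\le\Sigma u^u(2/w)^{u-1}\le r^{u/4-u+1}\le r^{-u/2}.
\end{equation}

\paragraph{The probability of failure.}
A \emph{trace} is a sequence of patterns $P_1,\dots,P_h$ on disjoint sets of gadgets, together with values for the gadgets that they touch. It defines contexts $\sigma_0,\dots,\sigma_h$ on sets $\emptyset=B_0\subset\dots\subset B_h$. Call the trace \emph{realized} if, for each $i\in[h]$, we have $|B_{i-1}|<u$, the context $\sigma_{i-1}$ is good, and $P_i$ has fewer than $u$ pieces and is critical for $g_{\sigma_{i-1}}$ at $\sigma_{i-1}$. This event is determined by $\mathcal F_{B_h}$. Give the trace weight $r^{|B_h|/2}$.

A pattern with $j$ pieces touches at most $j$ gadgets. Consider a realized trace. Given $\mathcal F_{B_h}$, the expected total weight of its realized one-step extensions is at most its own weight times
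\[ \sum_{j\ge1}(6\sqrt r)^{-j}\cdot2^j\cdot r^{j/2}=\frac12. \]
So the expected total weight of all realized traces is at most $2$.

The probability that some realized trace has $|B_h|\ge u$ is therefore at most $2r^{-u/2}$. By \eqref{eq:repair}, the probability that $\mathcal R_{\sigma_h}$ occurs for some realized trace is also at most $2r^{-u/2}$. If all contexts with $|B|<u$ are good, then every node of the tree ends a realized trace. Adding the failure probability from Lemma~\ref{la:good} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:matrix}(I)}

Let $u=\lfloor(k/2)^{1/d}\rfloor$ and $r=\lfloor n^{1/(7d)}\rfloor$. Since $k\le n^{1/140}$, we have $r\ge u^{20}$. We may assume that $u$ is large and $u\ge70d$, since otherwise $k^{1/d}=O(d)$.

Let $\Gamma_0$ consist of $u$ parallel edges from a source to a sink. For $1\le j\le d$, obtain $\Gamma_j$ by replacing every edge of $\Gamma_{j-1}$ with a gadget of length $u$. Obtain $\Gamma_{d+1}$ from $\Gamma_d$ in the same way, with gadgets of length $2$. Let $R_j$ be source-to-sink reachability in $\Gamma_j$, as a function of the edges. The random projection turns $R_j$ into $R_{j-1}$, and $R_0$ is the OR of $u$ variables.

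The graph $\Gamma_{d+1}$ is simple and layered, and it has length $2u^d\le k$. Its number of edges is at most $u(uw^2)^{d+1}\le r^{7d}$, which is at most both $n$ and $r^{u/10}$. So $R_{d+1}$ is a restriction of $\BMM_{n,k}$, and Lemma~\ref{la:two} applies at every level.

Suppose that a circuit of depth $2d+1$ and size at most $r^{u/4}$ computes $R_{d+1}$. Call a gate \emph{simple} if it has a decision tree of depth less than $u$. Every gate of height $1$ is an OR of literals and constants, or the negation of one. Since $5r^{-u/2}\cdot r^{u/4}<1$, Lemma~\ref{la:two}(ii) gives a projection to $R_d$ that makes all these gates simple.

Now suppose that all gates of height at most $h$ are simple, and take an OR gate of height $h+1$ or $h+2$. Each of its inputs is simple, an AND of simple functions, or an OR of simple functions. A simple function is a CNF of width less than $u$, and so is an AND of simple functions. The gate is therefore an OR of at most $r^{u/4}$ such CNFs. The same holds for the negation of an AND gate. By Lemma~\ref{la:two}(i) and a union bound, one further projection makes all gates of height at most $h+2$ simple.

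After $d$ such projections the output gate is simple. But it computes $R_0$, which has decision-tree depth $u$. So the size exceeds $r^{u/4}=n^{\Omega(k^{1/d}/d)}$.\qed

\section{Tradeoff (II) for permutation matrices}\label{sec:pmm}

In this section we prove Theorem~\ref{thm:matrix}(II). Variables now take values in $\Z_q$. A \emph{term} is a conjunction of equalities $x=a$ on distinct variables, and a decision tree queries the value of a variable.

\subsection{Pointer gadgets}

\begin{df}
An \emph{$s$-gadget} consists of \emph{step tables} $T_1,\dots,T_{32s}:\Z_q^7\to\Z_q$ and an \emph{output table} $T_0:\Z_q^8\to\Z_q$. Every table entry is a variable. The gadget has eight registers, initially $0$. Step $i$ looks up $T_i$ at the contents of the seven registers other than register $i\bmod8$, and adds the result to register $i\bmod 8$. The final contents $a\in\Z_q^8$ are the gadget's \emph{address}, and its \emph{value} is $T_0(a)$.
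\end{df}

Divide the steps into $4s$ \emph{windows} of eight consecutive steps. Suppose the tables in one window are uniformly random and the other step tables are fixed. The window adds an independent uniform value to each register, and every later step is a bijection. Hence
\begin{equation}\label{eq:window}
 \text{the address is uniformly distributed in }\Z_q^8.
\end{equation}

Given disjoint $s$-gadgets, define a random restriction $\rho$ as follows. Fix all step tables uniformly at random. In each gadget, leave the entry of $T_0$ at the resulting address \emph{live}, and fix the other entries uniformly at random. The value of each gadget is then its unique live variable.

\begin{la}[Pointer switching lemma]\label{la:pointer}
Let $q\ge16s$ and $t\ge1$. Let $f$ be a DNF on the variables of disjoint $s$-gadgets, with terms of width at most $s$. Under $\rho$, the function $f$ has decision-tree depth at least $t$ with probability at most $2q^{-t}$.
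\end{la}

\begin{proof}
Use the canonical decision tree. At each stage it takes the first term not falsified by $\rho$ and the answers so far, and queries the term's unanswered live variables. It outputs $1$ if the term has no such variables, and $0$ if no such term exists.

If this tree has depth at least $t$, then for some $e\ge t$, some branch makes exactly $e$ queries in an initial sequence of complete stages. Call this event $\mathcal B_e$. We show that $\Pr[\mathcal B_e]\le q^{-e}$, and the lemma follows by summing over $e\ge t$. For each $\rho$ in $\mathcal B_e$, fix such a branch, and let $C_1,\dots,C_h$ be its terms. They contain at most $se$ equalities in total. The $e$ queried variables lie in distinct gadgets.

\paragraph{Completing and erasing.}
Extend $\rho$ to a total assignment $x$ by giving the live variables uniform values. Without conditioning on $\mathcal B_e$, the assignment $x$ is uniform. Independently for each gadget, with probability $1/2$ erase all tables in one uniformly chosen window. Call the resulting partial assignment $\tilde x$. We say that the experiment \emph{succeeds} if $\mathcal B_e$ holds and
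\begin{enumerate}[\quad(a)]
\item each queried variable has, in $x$, the value required by the term that queried it;
\item no variable of $C_1,\dots,C_h$ is erased; and
\item at least $e/2$ of the queried gadgets have an erased window.
\end{enumerate}

Fix $\rho$ in $\mathcal B_e$. Condition (a) has probability $q^{-e}$. Call a gadget \emph{heavy} if it contains more than $2s$ of the equalities in $C_1,\dots,C_h$, so that there are at most $e/2$ heavy gadgets. Conditions (b) and (c) follow from these independent events:
\begin{itemize}
\item Each heavy gadget has nothing erased. This has probability $1/2$ per gadget.
\item Each queried gadget that is not heavy has an erased window, and that window avoids the terms. This has probability at least $1/4$ per gadget.
\item In each other gadget, the erasure avoids the terms. For a gadget containing $j\le2s$ equalities, this has probability at least $1-j/(8s)\ge2^{-j/(4s)}$.
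\end{itemize}
The product is at least $2^{-e/2}4^{-e}2^{-e/4}\ge8^{-e}$. Thus
\begin{equation}\label{eq:succ}
 \Pr[\text{success}]\ge(8q)^{-e}\,\Pr[\mathcal B_e].
\end{equation}

\paragraph{Decoding.}
On success, the queried variables can be recovered from $\tilde x$ and a short advice string. For each query, the advice gives its position in its term, its answer on the branch, and whether it ends a stage. There are at most $(2sq)^e$ such strings.

The decoder finds the first term that is satisfied by its current partial assignment, which is initially $\tilde x$. It reads off the queried variables, overwrites them with their answers, and repeats. At stage $i$ it finds $C_i$. Indeed, $C_i$ is satisfied by (a) and (b), and each earlier term has an equality that is false or erased.

Now fix the advice, the erased windows and $\tilde x$. These determine the decoder's output. By \eqref{eq:window}, the addresses of the gadgets with an erased window are still independent and uniform. Success with this advice requires the output to name at least $e/2$ of those addresses, which has probability at most $q^{-4e}$. Hence $\Pr[\text{success}]\le(2sq)^eq^{-4e}$. Together with \eqref{eq:succ}, this gives
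\[ \Pr[\mathcal B_e]\le(16s/q^2)^e\le q^{-e}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:matrix}(II)}

Let $t=\lfloor k^{1/d}/65^2\rfloor$ and $q=\lfloor n^{1/(8d+9)}\rfloor$. We may assume that $t\ge2$. Since $k\le n^{1/17}$, we have $q\ge16t$.

Let $P_1$ be the Boolean function stating that one $t$-gadget has value $0$. For $2\le j\le d$, obtain $P_j$ by replacing every variable of $P_{j-1}$ with the value of a fresh $t$-gadget. Obtain $P_{d+1}$ from $P_d$ in the same way, with $1$-gadgets. Restricting the lowest gadgets by $\rho$ turns $P_j$ into $P_{j-1}$.

\paragraph{Reduction to $\PMM_{n,k}$.}
We evaluate $P_{d+1}$ reversibly, using Bennett's method \cite{Ben73}. Use one output register and eight registers for each of the $d+1$ levels. To add the value of a gadget to a target register, run its steps forward, add the output entry to the target, and run the steps backward. Subtraction is similar. Above the lowest level, each table entry is added or subtracted by a recursive call.

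An $s$-gadget makes $64s+1$ calls. The program therefore has at most $65(65t)^d\le k$ elementary instructions. Each adds or subtracts one input variable in one register. The choice of variable depends only on the time and on the \emph{other} registers, because a call never modifies the registers that address it. So each instruction permutes the $q^{8d+9}\le n$ register states. Every entry of its matrix is either $0$ or an equality $[x=a]$.

The all-zero state returns to itself exactly when $P_{d+1}=1$. Number this state $1$, and pad with fixed points and identity matrices. A circuit for $\PMM_{n,k}$ now becomes a circuit for $P_{d+1}$ whose inputs are constants, equalities and negated equalities.

\paragraph{Depth reduction.}
Suppose that this circuit has depth $d+1$ and size less than $q^t/2$. A negated equality is an OR of equalities. So each gate of height $1$, or its negation, is a DNF of width $1$. By Lemma~\ref{la:pointer} with $s=1$ and a union bound, some restriction to $P_d$ gives all these gates decision trees of depth less than $t$.

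An OR of such trees is a DNF of width less than $t$, and an AND of them is the negation of one. So $d-1$ further applications of Lemma~\ref{la:pointer}, with $s=t$, give such trees for all gates of height at most $d$. The output gate now computes $P_1$. Thus $P_1$ or its negation is a DNF of width less than $t$, and some assignment to fewer than $t$ variables forces the value of $P_1$.

This is impossible. Such an assignment misses one of the $4t$ windows. By \eqref{eq:window}, the step tables can be completed so as to produce any address. Since $q^8>t$, we can choose an address whose output entry is unassigned, and then give that entry either a zero or a nonzero value. The size is therefore at least $q^t/2=n^{\Omega(k^{1/d}/d)}$.\qed

\end{document}
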